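\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Non-affine compactifications of affine surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the non-affine analytic compactifications of smooth complex affine surfaces, and we determine all affine surfaces that are biholomorphic to a non-affine algebraic surface. Apart from Serre's example, the non-affine surfaces that occur are spaces of initial conditions of Painlev\'e equations, and the affine ones are complements of anticanonical curves in del Pezzo surfaces.
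\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper is concerned with the compactifications of the complex manifold underlying an affine surface. Surfaces are smooth and connected unless stated otherwise. A \emph{pair} $(X,D)$ consists of a compact complex surface $X$ and a reduced curve $D\subset X$. It is a \emph{compactification} of $U$ if $X\setminus D$ is biholomorphic to $U$. We call the pair \emph{minimal} if $D$ contains no $(-1)$-curve; this can always be arranged, because we do not require normal crossings. We call it \emph{affine} if $X$ is projective and the variety $X\setminus D$ is affine.

A compactification of an affine surface need not be affine. The first example is \emph{Serre's pair}: $X$ is the projectivization of the non-split self-extension of $\OO$ on an elliptic curve, and $D$ is the section with $D^2=0$. Its complement is biholomorphic to $(\C^*)^2$ \cite[Chapter VI]{Ha}. There are non-algebraic examples too, namely certain Hopf surfaces and the \emph{Enoki surfaces} \cite{En}. The latter are the minimal surfaces of class VII containing a cycle of rational curves of square zero.

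A \emph{Sakai pair} consists of a rational surface $X$ and the support $D$ of an effective anticanonical divisor that has the configuration and multiplicities of a non-multiple fibre in Kodaira's list. Its type is \emph{elliptic} for $I_0$, \emph{multiplicative} for $I_n$ with $n\ge1$, and \emph{additive} otherwise. In the multiplicative case we write $q\in\Pic^0(D)\cong\C^*$ for the class of $\OO(D)|_D$; it is defined up to inversion. The spaces of initial conditions of the differential and discrete Painlev\'e equations are complements of Sakai pairs \cite{Sak}.

\begin{theorem}\label{thm:pairs}
Let $(X,D)$ be a minimal pair that is not affine. Then $X\setminus D$ is biholomorphic to an affine surface if and only if it contains no compact curve and $(X,D)$ is one of the following:
\begin{enumerate}
\item[(a)] Serre's pair;
\item[(b)] a Hopf surface with an elliptic curve;
\item[(c)] an Enoki surface with its cycle of rational curves;
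\item[(d)] a Sakai pair of additive type;
\item[(e)] a Sakai pair of multiplicative type with $|q|\neq1$.
\end{enumerate}
\end{theorem}

We denote a cycle of smooth rational curves by the sequence of its self-intersection numbers. Thus $(a,b)$ stands for two curves meeting transversally at two points.

\begin{theorem}\label{thm:affine}
An affine surface $U$ is biholomorphic to a non-affine algebraic surface if and only if $U\cong(\C^*)^2$ or $U\cong V\setminus\Delta$, where $V$ is a del Pezzo surface and $\Delta\in|-K_V|$ is one of the curves in Table~\ref{table}. In the first case the non-affine surface comes from Serre's pair. In the second it comes from a Sakai pair whose type is in the same row as $\Delta$.
\end{theorem}

\begin{table}[ht]
\begin{tabular}{|l|l|c|c|}
\hline
$D$ & $\Delta$ & $d$ & $\chi(U)$\\
\hline\hline
$I_n$, $1\le n\le9$ & smooth, $\Delta^2=n$ & $n$ & $12-n$\\ \hline
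$II,\ III,\ IV$ & irreducible nodal, $\Delta^2=1,2,3$ & $1,2,3$ & $10,9,8$\\ \hline
$I_n^*$, $0\le n\le4$ & $(0,n)$ & $4$ & $6-n$\\ \hline
$IV^*,\ III^*,\ II^*$ & $(1,1),\ (1,2),\ (1,3)$ & $3,2,1$ & $4,3,2$\\ \hline
\end{tabular}
\medskip
\caption{The two boundaries of $U$. Here $d$ is the absolute value of the determinant of the intersection matrix of $\Delta$.}\label{table}
\end{table}

The problem of finding all compactifications of a given affine variety was raised by Hirzebruch for $\C^n$. It was solved for $\C^2$ by Kodaira and Morrow \cite{Kod2,Mo}, and for $\C\times\C^*$ and $(\C^*)^2$ by Ueda and Suzuki \cite{U1,Su}. Shastri \cite{Sh} gave a topological approach to the last two cases. The question of how far the phenomenon in Serre's example extends was studied by Vo Van Tan and Sankaran \cite{Tan,San}. Nishino and Suzuki \cite{NS} restricted the curves along which a biholomorphism can have an essential singularity.

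Many of the biholomorphisms in Table~\ref{table} are known as Riemann--Hilbert correspondences: see \cite{IIS,PS,Bo} for additive types and \cite{JR,JMR} for $q$-Painlev\'e VI. For the last two rows, N\'emethi and Szab\'o \cite{NSz} identified the two boundary $3$-manifolds by Neumann's plumbing calculus \cite{Neu}. The main content of Theorems~\ref{thm:pairs} and~\ref{thm:affine} is that the lists are complete, with no hypothesis on the affine surface. To show that they are also sharp for all values of the parameters, we use Demailly's characterization of affine varieties \cite{Dem} in place of monodromy data.

\section{Structure of the compactifications}\label{sec:structure}

\subsection{The null cycle}\label{subsec:null}

Let $(X,D)$ be a minimal pair that is not affine, and assume that $U=X\setminus D$ is Stein. Then $U$ has one end, so $D$ is connected, and every other curve in $X$ meets $D$.

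The intersection matrix of $D$ is not negative definite. Otherwise $D$ could be contracted to a normal point, and all holomorphic functions on $U$ would be constant. It has no positive eigenvalue either. Otherwise $X$ would be projective, and $D$ would be the support of an effective divisor having positive degree on each of its components. This divisor would be ample by Nakai's criterion.

The matrix is therefore negative semi-definite. Its kernel is generated by a primitive effective divisor $Z$ with support $D$, and
\begin{equation}\label{eq:Z}
B\cdot Z>0\quad\text{for every irreducible curve } B\not\subset D.
\end{equation}
It follows that \emph{a meromorphic function on $X$ that is holomorphic on $U$ is constant}. Indeed, a general level curve would be linearly equivalent to a divisor supported on $D$, contrary to \eqref{eq:Z}. These two facts also hold for a Sakai pair without compact curves in its complement.

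\subsection{Semistable reduction}\label{subsec:cover}

Semistable reduction can be carried out near $D$ even though $Z$ does not move. Blow up until $D$ has simple normal crossings, and pull back $Z$; this preserves $K\cdot Z$. On a regular neighbourhood $N$ of $D$ the bundle $\OO(Z)$ is topologically trivial. By the exponential sequence, it has a $k$-th root $L$ for every $k$.

Take $k$ divisible by all the multiplicities of $Z$, and normalize the associated cyclic cover. We keep one connected component, and denote its Galois group by $G$. Locally the cover is the normalization of $s^k=x^ay^b$. Hence $C=\{s=0\}$ is a reduced nodal curve, and near a node the surface has the form $uv=s^m$. The logarithmic ramification formula gives
\begin{equation}\label{eq:genus}
2p_a(C)-2=\frac{|G|}{k}\,K\cdot Z.
\end{equation}
If $p_a(C)\ge1$, we resolve the singularities minimally and then successively contract the $(-1)$-curves of $C$. This gives the \emph{minimal model}, on which $G$ still acts. If $p_a(C)\ge2$, contracting also the chains of $(-2)$-curves gives the \emph{stable model}.

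The next lemma is of the kind established in \cite{NS}. We give a direct proof.

\begin{lem}\label{lem:Picard}
Assume $K\cdot Z>0$. Then a holomorphic map from the punctured disc to $U$ that tends to $D$ at the puncture extends to a holomorphic map from the disc to $X$.
\end{lem}

\begin{proof}
We work on the stable model, with a fixed Hermitian metric. We claim that holomorphic discs in a sufficiently small punctured neighbourhood of $C$ have uniformly bounded derivative at the origin. If not, Brody's lemma gives a non-constant entire curve in $C$ that is a limit of maps avoiding $C$. It cannot pass through a node, by Hurwitz's theorem applied to $u$ and $v$. But the smooth locus of a stable curve is hyperbolic, and the claim follows.

The punctured neighbourhood is thus hyperbolically embedded. By the Kwack--Kobayashi theorem \cite[Section 6.3]{Kob}, maps from the punctured disc into it extend across the puncture. Our map lifts to it after the substitution $\zeta\mapsto\zeta^k$, so it extends as well.
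\end{proof}

\subsection{The possible pairs}

\begin{lem}\label{lem:list}
If $U$ is biholomorphic to an affine surface, then $(X,D)$ is a Sakai pair or one of the pairs \textup{(a)}, \textup{(b)}, \textup{(c)}.
\end{lem}

\begin{proof}
Suppose $K\cdot Z>0$, and let $f$ be a non-constant regular function on the affine surface. The curves $f=0$ and $f=1$ are properly parametrized by compact Riemann surfaces with finitely many punctures. By Lemma~\ref{lem:Picard}, their closures in $X$ are analytic. So $f$ omits $0$ and $1$ near all but finitely many points of $D$. By the big Picard theorem and Levi's extension theorem, $f$ is meromorphic on $X$. This contradicts Subsection~\ref{subsec:null}.

If $D$ is reducible, minimality shows that $K$ has non-negative degree on each component. So $K\cdot Z<0$ would force $D$ to be a smooth rational curve of square zero, whose deformations contradict \eqref{eq:Z}. We conclude that $K$ has degree zero on every component of $D$. Hence $Z$ is in Kodaira's list.

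Assume that $X$ is not projective. If its algebraic dimension were one, all curves would lie in fibres of an elliptic fibration, contrary to \eqref{eq:Z}. So the algebraic dimension is zero. The N\'eron--Severi lattice is negative semi-definite, so every curve is orthogonal to $Z$ and lies in $D$. In particular $X$ is minimal. It is not a torus, as it contains a curve. It is not a K3 surface, as $Z$ does not move. Hence it is of class VII. If $b_2(X)=0$, the presence of a curve makes it a Hopf surface \cite{Kod1}. If $b_2(X)>0$, the presence of a non-zero divisor of square zero makes it an Enoki surface, and this divisor is a multiple of the cycle \cite{En}.

Assume now that $X$ is projective. By \eqref{eq:Z}, an effective divisor orthogonal to all components of $D$ is a multiple of $Z$. If $\kappa(X)\ge0$, it follows that $K\sim_{\mathbb Q}cZ$ with $c\ge0$. Log abundance, applied to $K+\eps Z$ for small rational $\eps>0$, then shows that $Z$ is semi-ample, which is impossible.

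If $X$ is rational, then $|K+Z|\neq\emptyset$ by Riemann--Roch. Thus $K\sim(m-1)Z$ with $m\ge0$. Necessarily $m=0$, and we have a Sakai pair.

Finally, let $X$ be ruled over an irrational curve. Since $Z^2=K\cdot Z=0$, the curve $D$ is not contained in a fibre. It therefore has an irrational component, so it is smooth elliptic and \'etale over the base. After base change by $D$ it splits into disjoint sections. The corresponding connected cover of $U$ is Stein and has one end, so $D$ is itself a section. By \eqref{eq:Z}, all fibres are irreducible and no section is disjoint from $D$. Thus $X$ comes from a non-split extension of line bundles of degree zero, and we have Serre's pair.
\end{proof}

\section{Plumbing calculus}\label{sec:plumbing}

Let $\Delta$ be a connected curve with simple normal crossings and intersection matrix $Q$. Let $N(\Delta)$ be a regular neighbourhood, and let $Y$ be its boundary. Then $\pi_1(Y)\to\pi_1(\Delta)$ is onto, and
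\begin{equation}\label{eq:H1}
H_1(Y,\Z)\cong\operatorname{coker}Q\oplus H_1(\Delta,\Z).
\end{equation}
We use the following standard facts; see \cite{Neu}.

For a curve in Kodaira's list, $Y$ is a torus bundle over the circle with virtually nilpotent fundamental group. Its first Betti number is $3$, $2$ or $1$ for elliptic, multiplicative or additive type respectively. The torsion of $H_1(Y,\Z)$ has the order $d$ shown in Table~\ref{table}. For $I_n$, the manifold $Y$ is the circle bundle of Euler number $+n$ over the torus. It is not oriented homotopy equivalent to such a bundle with negative Euler number. For a negative definite cycle of spheres, $Y$ is a torus bundle with hyperbolic monodromy, so $\pi_1(Y)$ is not virtually nilpotent.

\begin{lem}\label{lem:plumbing}
Let $U$ be an affine surface biholomorphic to $X\setminus D$. If $(X,D)$ is Serre's pair, then $U\cong(\C^*)^2$. If it is a Sakai pair, then it is not of elliptic type, and $U\cong V\setminus\Delta$ with $V$ del Pezzo and $\Delta\in|-K_V|$ in the same row of Table~\ref{table} as $D$.
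\end{lem}

\begin{proof}
Write $U=V\setminus\Delta$ with $V$ projective and $\Delta$ a simple normal crossing curve. Both $Y=\partial N(\Delta)$ and $\partial N(D)$ are cross-sections of the end of $U$, so they are oriented homotopy equivalent. Thus $Y$ is aspherical, hence irreducible, and $\pi_1(Y)$ is solvable.

\emph{Step 1: the core of $\Delta$.} The group $\pi_1(\Delta)$ is solvable, and it is a free product of surface groups and a free group. So it is trivial, $\Z$ or $\Z^2$. Since $\Delta$ supports an ample divisor, the Hodge index theorem shows that $\ker Q$ consists of numerically trivial divisors. The Gysin sequence and \eqref{eq:H1} now give
$$
b_1(U)=b_1(V)+\dim\ker Q,\qquad b_1(Y)=b_1(\Delta)+\dim\ker Q.
$$
For a Sakai pair, the components of $D$ are independent in $H^2(X)$, so $b_1(U)=0$. Therefore $b_1(V)=0$, $Q$ is non-degenerate and $b_1(Y)=b_1(\Delta)\le2$. This excludes the elliptic type. For Serre's pair, $b_1(U)=2$ and $b_1(Y)=3$. As $b_1(V)$ is even, we get $b_1(V)=0$, $\dim\ker Q=2$ and $b_1(\Delta)=1$.

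Thus $\Delta$ consists of a core $\Delta_0$ and of trees of rational curves, each attached to the core at one point. The core is an elliptic curve in the multiplicative case, and a cycle of rational curves in the other cases.

\emph{Step 2: removing the trees.} Let $\Theta$ be one of the trees, and let $W\subset Y$ be the part lying over it. Let $\mu\subset\partial W$ be a meridian of the adjacent component of $\Delta_0$. Up to isotopy, $\mu$ lies on a non-separating torus in $Y\setminus W$, namely the torus over a node of the cycle or over a non-separating loop of the elliptic curve. Such tori are incompressible, so $\mu$ has infinite order.

The torus $\partial W$ is compressible. Otherwise $\pi_1(Y)$ would be an amalgam over $\pi_1(\partial W)$. This subgroup is proper in $\pi_1(W)$, because $H_1(\partial W,\R)\to H_1(W,\R)$ has a kernel. It has infinite index in the other factor, because it dies in $\pi_1(\Delta_0)$. Such an amalgam is not solvable.

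Since $\partial W$ contains $\mu$, it does not lie in a ball, and so it bounds a solid torus. This must be $W$, because the other side contains a non-separating torus. The circle fibration with fibre $\mu$ therefore extends over $W$ as a Seifert fibration. We do this for all the trees. The piece of $Y$ belonging to a component of $\Delta_0$ is then Seifert fibred over an annulus or a torus, and it is $\pi_1$-injective. By solvability, it has no multiple fibres.

It follows that $\partial N(\Theta)$, which is $W$ filled along $\mu$, is $S^3$, and that $\Delta_0$ meets it in an unknot. Replace each $N(\Theta)$ by a ball. We obtain a plumbing with boundary $Y$ along the graph of $\Delta_0$, with new Euler numbers. If $Q'$ is its intersection matrix, then
$$
Q\cong Q'\oplus\bigoplus_\Theta Q_\Theta,
$$
and each $Q_\Theta$ is unimodular.

By the facts recalled above, $Q'$ is not negative definite. Its kernel has dimension $0$ or $2$ and its graph is connected, so it is not negative semi-definite either. As $Q$ has only one positive eigenvalue, every $Q_\Theta$ is negative definite. By Mumford's theorem \cite{Mu}, $\Theta$ contracts to a smooth point. The image of $\Delta_0$ is smooth there, since its link is unknotted. We may therefore assume $\Delta=\Delta_0$.

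Now $\omega_\Delta$ is trivial and $H^1(V,K_V)=0$, so $|K_V+\Delta|\neq\emptyset$. This class is orthogonal to an ample divisor supported on $\Delta$. Hence $K_V+\Delta\sim0$, and $V$ is rational. In the multiplicative case, $\Delta$ is ample with $\Delta^2=d=n$, as required. In Serre's case $\chi(U)=0$, which characterizes the toric pairs among rational surfaces with an anticanonical cycle \cite{Fr}. So $U\cong(\C^*)^2$.

\emph{Step 3: normal form of the cycle.} In the additive case, $1\le|\det Q|\le4$. We may blow up nodes of $\Delta$ and contract $(-1)$-components. In particular we may use the elementary transformation
$$
(\dots,a,0,b,\dots)\longleftrightarrow(\dots,a+1,0,b-1,\dots).
$$
First contract $(-1)$-components for as long as possible. If $\Delta$ becomes irreducible, then $1\le\Delta^2\le4$. When $\Delta^2=4$, we blow up the node and get $(0,-1)$. If $\Delta$ stays reducible, some component has non-negative square, and we blow up nodes until that square is zero. We reach either a cycle $(0,n)$ with $n\in\Z$ or, after elementary transformations, a cycle $(0,0,R)$ with $R$ a non-empty chain.

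Suppose that $R$ has at least two components. Each of them is disjoint from one of the two $0$-curves. It therefore has negative square, by the Hodge index theorem and the non-degeneracy of $Q$. We contract any $(-1)$-curve in $R$. If this changes one of the zeros, an elementary transformation at the other restores it. In the end, either $R$ has one component or all its weights are at most $-2$.

The cycle $(0,0,m)$ has determinant $2-m$, which must be positive because $Q$ has signature $(1,2)$. When $R$ is longer and has weights at most $-2$, we have $|\det Q|\ge4$, with equality only if all these weights are $-2$. So we are left with the cycles
$$
(0,0,m)\sim(1,m+2)\quad(m=-1,0,1),\qquad (0,0,\underbrace{-2,\dots,-2}_{n})\sim(0,n).
$$
The values of $(|\det Q|,\chi(U))$ are $(e,11-e)$ for a nodal curve of square $e\le3$, $(4,6-n)$ for $(0,n)$, and $(4-n,5-n)$ for $(1,n)$. They must agree with $(d,12-\chi(D))$. This determines the row, and it excludes $(0,n)$ with $n<0$. The upper bounds on $n$ in the table hold because $D$ has at most nine components. In all the remaining cases $-K_V=\Delta$ is ample by Nakai's criterion.
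\end{proof}

\section{Affine structures on the complements of Sakai pairs}\label{sec:existence}

We use the following theorem of Demailly \cite[Th\'eor\`eme 9.1]{Dem}. Let $U$ be a complex surface with finite even Betti numbers. Suppose that it has a smooth strictly plurisubharmonic exhaustion $\varphi$ such that
$$
\int_U(dd^c\varphi)^2<\infty,\qquad \operatorname{Ric}(dd^ce^\varphi)\ge-\tfrac12dd^c\psi
$$
for a continuous function $\psi\le A\varphi+B$. Then $U$ has the structure of an affine variety, in which every holomorphic function $f$ with $\log|f|\le A'\varphi+B'$ is regular.

\begin{lem}\label{lem:existence}
Let $(X,D)$ be as in \textup{(d)} or \textup{(e)}, with no compact curve in $U=X\setminus D$. Let $\Omega$ be a $2$-form on $X$ with divisor $-Z$. Then the complex manifold $U$ has the structure of an affine variety on which $\Omega$ is regular.
\end{lem}

We first construct $\varphi$ near $D$. Ueda and Koike \cite{U2,U3,Koi} constructed strictly plurisubharmonic functions near such curves, with any growth exponent above a critical one. To obtain finite Monge--Amp\`ere mass, we have to work at the critical growth itself.

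\subsection{Charts along a cycle}\label{subsec:charts}

Let $C=C_1+\dots+C_b$ be a cycle of rational curves in a surface, with $C\cdot C_i=0$ for all $i$. Cover it by a bidisc around each node and a neighbourhood of an annulus in each component, so that only consecutive charts overlap. We write $\delta f=f_\beta-f_\alpha$ for the \v{C}ech coboundary. Let $\eps$ be the cocycle equal to $1$ on the overlap that closes the cycle, and to $0$ on the others. It spans both $H^1(C,\C)$ and $H^1(C,\OO_C)$.

Choose local equations $t_\alpha$ of $C$ whose ratios are constant along $C$. Let $z_i$ extend a coordinate on $C_i$ with a pole at $C_{i-1}$ and a zero at $C_{i+1}$. Put $y=z_it^i$ on the $i$-th annulus. On the following bidisc put $y=xt^i$, where $x$ is a local equation of $C_{i+1}$. Then
\begin{equation}\label{eq:y}
\delta\log|y|=\pm b\,\eps\log|t|+\re a,\qquad \log|y|=O(|\log|t||),
\end{equation}
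for a holomorphic cocycle $a$. The sign can be reversed by inverting $y$. The form $d\log t\wedge d\log y$ generates $K(C)$ at the nodes.

\subsection{Multiplicative type}\label{subsec:mult}

Take $C=D$. Replacing $q$ by $q^{-1}$ if necessary, we have $t_\beta=q^\eps t_\alpha(1+O(t))$. After multiplying the $y_\alpha$ by exponentials of holomorphic functions, we may assume that $a=c\eps+O(t)$ with $c$ constant. Along $D$, the forms $d\log t\wedge d\log y$ then glue to a section of the trivial bundle $K(D)|_D$. It is non-zero at the nodes, hence everywhere.

Since $|q|\neq1$, there is a real quadratic polynomial $P$ with
$$
P(v+\log|q|)-P(v)=\mp bv-\re c.
$$
Choose the sign in \eqref{eq:y} so that $P''>0$. Put
$$
\rho_\alpha=\log|y_\alpha|+P(\log|t_\alpha|),\qquad \varphi_\alpha=\rho_\alpha-\log\rho_\alpha,\qquad T=-\log|t|.
$$
Then $\rho_\alpha\asymp T^2$, and
$$
i\partial\bar\partial\varphi_\alpha=\frac{P''}{4}\Bigl(1-\frac1{\rho_\alpha}\Bigr)\,i\,d\log t\wedge d\log\bar t+\frac{i\,\partial\rho_\alpha\wedge\bar\partial\rho_\alpha}{\rho_\alpha^2}.
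$$
In the frame $d\log t$, $d\log y$, this form is positive and bounded, with determinant $\asymp T^{-4}$. The differences $\delta\varphi$ and their logarithmic derivatives of order at most two are $O(|t|T^A)$ for some $A$.

A partition of unity therefore gives a strictly plurisubharmonic function $\varphi\asymp T^2$ near $D$, whose Levi form is comparable to those of the $\varphi_\alpha$. Its Monge--Amp\`ere mass is finite, because $\{T\le R\}$ has logarithmic volume $O(R^2)$.

\subsection{Additive type}\label{subsec:add}

We work on the minimal model of Subsection~\ref{subsec:cover}. By \eqref{eq:genus}, $C$ is an elliptic curve or a cycle. The normal crossing model of $D$ is a tree of rational curves, so $L|_D$ is trivial. Consequently the normal bundle of $C$ is trivial. Also $H^1(C,\C)^G=H^1(D,\C)=0$. Let $\J$ be the ideal sheaf of $C$.

There is a largest $\nu\ge1$ for which $C$ has local equations $s_\alpha$ with $s_\beta/s_\alpha\in1+\J^\nu$. Indeed, if $\nu$ could be arbitrarily large, the product of the $G$-translates of $1/s$ would be a non-zero invariant principal part along $C$. All our models have rational singularities, so it would descend to a principal part along $D$. As $H^1(X,\OO)=0$, this would give a non-constant regular function on $X\setminus D$, contrary to Subsection~\ref{subsec:null}.

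By maximality, the Ueda class $u=[\delta\log s]$ spans $H^1(\J^\nu/\J^{\nu+1})\cong\C$. It is $G$-invariant, because it is the obstruction to trivializing $\OO(-C)$ modulo $\J^{\nu+1}$.

Fix a large integer $l$. For $j\ge0$ with $j\neq\nu$, the cocycle $\delta(s^{j-\nu})$ lies in $\J^j$, and its leading class $(j-\nu)s^{j-\nu}u$ spans $H^1(\J^j/\J^{j+1})$. Removing leading terms one at a time, we see that the image of
$$
H^1(\OO/\J^l)\longrightarrow H^1(\J^{-\nu}/\J^l)
$$
is a quotient of $\C u$. In particular $G$ acts trivially on it. So every holomorphic cocycle $a$ can be written as
\begin{equation}\label{eq:solve}
a\equiv\delta F+c\,\delta\log s\pmod{\J^l},\qquad F_\alpha\in\J^{-\nu},\quad c\in\C.
\end{equation}
If $a$ is locally constant we may take $c=0$, since $H^1(C,\C)^G=0$.

The sections $s^{-1},\dots,s^{-\nu}$ span $H^0(\J^{-\nu}/\OO)$. Hence $F_\alpha=P(1/s_\alpha)+f_\alpha$, with $P$ a polynomial and $f_\alpha$ holomorphic. If $p$ is the coefficient of degree $\nu$ in $P$, then
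\begin{equation}\label{eq:lead}
[a]=-\nu p\,s^{-\nu}u\quad\text{in } H^1(C,\OO_C).
\end{equation}
We call a function \emph{negligible} if it and its derivatives of order at most two are $O(|s|^{l-A})$, with $A$ independent of $l$. We now define local pluriharmonic functions $x_j=\re F_j$, $j=1,2$, and a convex function $S$ of them, such that $\delta S$ is negligible. We write $r=|x_1|+|x_2|$.

\emph{Smooth $C$.} Let $F_1,F_2$ solve \eqref{eq:solve}, with $c=0$, for a basis $a_1,a_2$ of $H^1(C,i\R)$. Then $\delta x_j$ is negligible. By \eqref{eq:lead}, the coefficients $p_1,p_2$ are independent over $\R$, so $r\asymp|s|^{-\nu}$. On $C$, the cochain $p_1f_2-p_2f_1$ has coboundary $p_1a_2-p_2a_1$, which is non-zero in $H^1(C,\C)$. Its differential is therefore a nowhere vanishing $1$-form on $C$. It follows that
\begin{equation}\label{eq:frame}
dF_1\wedge dF_2\quad\text{generates}\quad K((\nu+1)C).
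\end{equation}
We put $S=x_1^4+x_2^4$.

\emph{Singular $C$.} Let $w$ solve $\delta w\equiv\eps$. By \eqref{eq:lead}, it has a pole of order exactly $\nu$. The group $G$ acts on $\eps$ by signs, so after averaging we have $\sigma^*w=\pm w+O(1)$ for $\sigma\in G$.

Put $\kappa=b/\nu$. Choose the sign in \eqref{eq:y} so that $\delta\log|y|-\kappa\eps\log|w|$ is the real part of a holomorphic cocycle. Up to a negligible term, $\delta(w\log w)-\eps\log w$ is a holomorphic cocycle too. We apply \eqref{eq:solve}, in which $\delta\log w$ may replace $\delta\log s$. This gives $F$ and $c$ such that
$$
\log|y|-\re\bigl((\kappa w+c)\log w+F\bigr)
$$
has negligible coboundary. Adding a constant to $w$, we may assume $c=0$.

Put $F_1=-iw$ and $F_2=\log y-\kappa w\log w-F$. Along $C$, the forms $dF_1\wedge dF_2$ glue to a section of the trivial bundle $K((\nu+1)C)|_C$. It is non-zero at the nodes, so \eqref{eq:frame} holds again.

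Now $x_1=\im w$, while $x_2$ depends on the branch of the logarithm. Let $\xi$ be its value for the principal branch of $\log w$. Let $\eta$ be its value when the principal branch of $\log(-w)$ is used instead. Then
$$
\xi-\eta=\pi\kappa|x_1|,\qquad \xi,\ \eta=-\kappa\re w\,\log|w|+O(|w|).
$$
For either choice, $r\asymp|w|+|\re w|\log|w|$. Put $S=\sum\max(\ell,0)^4$, where $\ell$ runs over the six functions
$$
\pm x_1,\qquad -\xi\pm\pi\kappa x_1,\qquad \eta\pm\pi\kappa x_1.
$$
For large $|w|$, the terms involving $\xi$ vanish in a sector around its branch cut, and likewise for $\eta$. So $S$ is locally a $C^3$ function of $(x_1,\xi)$ or of $(x_1,\eta)$.

If $x_1\neq0$, then $|x_1|$ and at least one of $-\xi+\pi\kappa|x_1|$ and $\eta+\pi\kappa|x_1|$ are positive. If $x_1/r$ is small, then either both $\xi$-terms or both $\eta$-terms are comparable to $r$. So at every point two independent forms $\ell$ are positive and comparable to $r$.

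\emph{The function $\varphi$.} In both cases $S$ is homogeneous of degree four, and the eigenvalues of its Hessian are $\asymp r^2$. Put $\varphi_\alpha=(1+S)^{1/4}$. As a function of $(x_1,x_2)$ it has Hessian
$$
\tfrac14(1+S)^{-3/4}\Bigl(\operatorname{Hess}S-\frac{3\,dS\otimes dS}{4(1+S)}\Bigr).
$$
By Euler's identity, the form in brackets has eigenvalues $1$ and $(1+S)^{-1}$ relative to $\operatorname{Hess}S$. So the Hessian of $\varphi_\alpha$ is $\gtrsim r^{-5}$, with determinant $\asymp r^{-6}$. By \eqref{eq:frame}, the Levi form of $\varphi_\alpha$ is bounded below by a power of $|s|$ that does not depend on $l$. Since $r\gtrsim|s|^{-\nu}$, its Monge--Amp\`ere density is $O(|s|^{4\nu-2})$.

For large $l$, a partition of unity therefore gives a strictly plurisubharmonic function $\varphi_0\asymp r$ of finite mass. Put $\varphi=\sum_{\sigma\in G}\sigma^*\varphi_0$; it descends to a punctured neighbourhood of $D$. Our formulas for $r$ show that $\varphi\le A\varphi_0$ for some $A$. For large $B$, the function $\max(\varphi+B,2A\varphi_0)$ equals $2A\varphi_0$ near $C$. It equals $\varphi+B$ outside a neighbourhood of $C$ that shrinks to $C$ as $B\to\infty$. By Stokes' theorem, its mass is finite and independent of $B$. Hence $\varphi$ has finite mass.

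\subsection{Proof of Lemma~\ref{lem:existence}}

We may make $\varphi$ smooth by approximation in the strong $C^2$ topology. The surface $U$ is strongly pseudoconvex and has no compact curves, so it is Stein. We can therefore modify $\varphi$ on a compact set and extend it to a strictly plurisubharmonic exhaustion of $U$.

Write $s=t$ in the multiplicative case. In both cases $\log(1/|s|)=O(\varphi)$. The first two derivatives of $\varphi$ and the quantities $|\Omega|^{\pm1}$ are bounded by powers of $1/|s|$. Hence the Ricci potential
$$
\psi=\log\frac{(dd^ce^\varphi)^2}{\Omega\wedge\bar\Omega}
$$
is at most $A\varphi+B$, and Demailly's theorem applies.

For large $A$, H\"ormander's estimates give holomorphic functions $f_1,f_2$ with $df_1\wedge df_2\not\equiv0$ and $\int|f_j|^2e^{-A\varphi}\,\Omega\wedge\bar\Omega<\infty$. Apply Cauchy's inequalities on coordinate balls whose radius is a high power of $|s|$. They show that $f_1$, $f_2$ and $df_1\wedge df_2/\Omega$ are bounded by $e^{A'\varphi+B'}$. These three functions are therefore regular. So $\Omega$ is both rational and holomorphic, hence regular. \qed

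\section{The case of a unitary normal bundle}

For Diophantine $q$, the next lemma follows from \cite{Koi}. We use Ueda's majorant method \cite{U2}, and we avoid the small divisors by applying the maximum principle in the variable $q$. See \cite{PM} for a related use of a complex parameter.

\begin{lem}\label{lem:unitary}
If $(X,D)$ is a multiplicative Sakai pair with $|q|=1$, then $X\setminus D$ is not Stein.
\end{lem}

\begin{proof}
\emph{Step 1: a family.} A $(-1)$-curve of $X$ meets $D$ at one smooth point. Contract it to obtain a surface $X_0$, and blow up instead a variable smooth point of the same component. We get a family of Sakai pairs $(X_\lambda,D)$, parametrized by the class $\lambda\in\C^*$ of the conormal bundle. Put
$$
\Lambda_k=\{e^{-1/k}\le|\lambda|\le e^{1/k}\}\quad(k\ge1),\qquad \Lambda_0=\Lambda_1.
$$

In $X_0$, the normalization of each component of $D$ has negative normal bundle. On a small immersed neighbourhood of it, line bundles are therefore determined by their degree. So we can choose $z_i$ in Subsection~\ref{subsec:charts} with divisor equal to the difference of the two transversal branches of $D$. We use $z_i$ and $1/z_{i+1}$ as coordinates on the bidiscs. We take the bidiscs small enough to avoid the moving point for $\lambda\in\Lambda_1$.

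On each overlap, let $\alpha$ denote the annular chart and $\beta$ the bidisc. The two charts share a coordinate $z$, and the second coordinate $z'$ of the bidisc is $O(t_\alpha)$. We choose the local equations to be holomorphic in $\lambda$, with $t_\beta=\lambda^\eps t_\alpha(1+O(t_\alpha))$.

\emph{Step 2: the equation.} We look for new local equations with $s_\beta=\lambda^\eps s_\alpha$, defined on each chart by
$$
t=s\bigl(1+h(s)\bigr),\qquad h(\tau)=\sum_{k\ge1}h_k\tau^k.
$$
On an annulus, $h_k$ is a function of $z$. On a bidisc, it is a function of $z$ plus a function of $z'$. We require $h_k$ to be holomorphic in $\lambda\in\Lambda_k$, and we use the norm
$$
\|h\|=\sum_k\varrho^k\sup_{\lambda\in\Lambda_k}\|h_k\|_\infty
$$
for a small $\varrho>0$. It is submultiplicative because the $\Lambda_k$ are nested. The substitution $\tau\mapsto\lambda\tau$ increases it by a factor of at most $e$.

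On an overlap, substitute $t_\alpha=\tau(1+h_\alpha(z,\tau))$ into $t_\beta$ and $z'$. Our condition becomes $t_\beta/(\lambda^\eps\tau)=1+h_\beta(z,z',\lambda^\eps\tau)$. We write this as
\begin{equation}\label{eq:Schroeder}
h_\alpha(z,\tau)-h_\beta(z,0,\lambda^\eps\tau)=E(h).
\end{equation}
The coefficient $E_k$ of $\tau^k$ depends only on $h_1,\dots,h_{k-1}$. If $\|h\|\le1$, then $t_\alpha$ and $z'$ have norm $O(\varrho)$. Taylor expansion in these two variables gives $\|E(h)\|\le M\varrho$, with $M$ independent of the small number $\varrho$.

\emph{Step 3: solution.} Suppose that \eqref{eq:Schroeder} has been solved modulo $\tau^k$. We must then solve $h_{\alpha,k}-\lambda^{k\eps}h_{\beta,k}=E_k$ on $D$. Laurent decomposition on the overlaps reduces this to a cyclic linear system for constants, with determinant $\pm(\lambda^k-1)$. So for $\lambda\in\Lambda_k$ with $\lambda^k\neq1$ there is a unique solution, and
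$$
\|h_k\|_\infty\le M'\,\|E_k\|_\infty/|\lambda^k-1|
$$
with $M'$ independent of $k$. At a $k$-th root of unity the solution has at most a simple pole. The pole is absent if the equation is solvable there.

We show that this is always the case. Let $\lambda$ have order $m$ dividing $k$. Since $H^1(X_\lambda,\OO)=0$, the restriction sequences to $D$ give $h^0(mD)=2$. So there is a holomorphic function $f$ near $D$ with divisor $mD$. Suitable $m$-th roots $s'$ of $f$ satisfy $s'_\beta=\lambda^\eps s'_\alpha$ exactly. If $s$ is our approximate solution, then $s/s'$ is a section of $\OO_{kD}$. Every such section is a polynomial $P(f)$, because $\OO(-jD)|_D$ has a non-zero section only when $m$ divides $j$. Thus $s'P(f)$ is an exact solution that agrees with $s$ modulo $t^{k+1}$. This proves solvability.

Hence $h_k$ is holomorphic on $\Lambda_k$. On $\partial\Lambda_k$ we have $|\lambda^k-1|\ge1/2$, so the maximum principle gives
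$$
\sup_{\Lambda_k}\|h_k\|_\infty\le2M'\sup_{\Lambda_k}\|E_k\|_\infty.
$$
Choose $\varrho$ with $2MM'\varrho\le1$. By induction on $k$, all truncations of $h$ then have norm at most $1$. So the series converges for every $\lambda$ on the unit circle.

For such $\lambda$, the function $|s|$ is well defined near $D$. Its small non-zero level sets are compact subsets of $X_\lambda\setminus D$ foliated by holomorphic curves. A strictly plurisubharmonic function cannot attain a maximum on such a set. So $X_\lambda\setminus D$ is not Stein.
\end{proof}

\section{Proof of Theorems~\ref{thm:pairs} and~\ref{thm:affine}}

\subsection{Proof of Theorem~\ref{thm:pairs}}

Necessity follows from Lemmas~\ref{lem:list}, \ref{lem:plumbing} and~\ref{lem:unitary}. Sufficiency is Serre's observation in case (a), and Lemma~\ref{lem:existence} in cases (d) and (e).

In case (b), $D$ is the only curve on $X$. By \cite{Kod1}, $X$ is then the quotient of $\C^2\setminus\{0\}$ by the maps
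$$
(z_1,z_2)\mapsto(a^mz_1+z_2^m,\ az_2),\qquad (z_1,z_2)\mapsto(\zeta^mz_1,\ \zeta z_2),
$$
where $0<|a|<1$ and $\zeta$ is a root of unity. The coordinates $z_1/z_2^m$ and $\log z_2$ identify $X\setminus D$ with the quotient of $\C^2$ by two $\C$-independent translations, that is, with $(\C^*)^2$.

In case (c), $X\setminus D$ is an affine line bundle of negative degree over an elliptic curve \cite{En}. It is thus the complement of a section of positive square in a ruled surface. This section meets every other curve, so it is ample. \qed

\subsection{Periods}

Necessity in Theorem~\ref{thm:affine}, together with the statement about types, follows from Lemmas~\ref{lem:list} and~\ref{lem:plumbing}. To see that every $(V,\Delta)$ in the table occurs, we compare periods.

Let $\Delta^\perp\subset\Pic V$ be the orthogonal complement of the components of $\Delta$; it is negative definite. There is an exact sequence
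$$
0\to H^1(\Delta,\Z)\to H_2(V\setminus\Delta,\Z)\to\Delta^\perp\to0,
$$
whose first term is the radical of the intersection form. Integrating a $2$-form with divisor $-\Delta$ gives the period homomorphism $\Pi\colon H_2(V\setminus\Delta,\Z)\to\C$. By the residue formula, $\Pi$ is injective on the radical, and the quotient of $\C$ by the image of the radical is $\Pic^0(\Delta)$. The induced map $\Delta^\perp\to\Pic^0(\Delta)$ is restriction of line bundles. (See \cite{Fr} for cycles; for smooth $\Delta$ this is Abel's theorem.) We need the following unmarked form of the Torelli theorem.

\begin{lem}\label{lem:Torelli}
Let $(V,\Delta)$ and $(V',\Delta')$ correspond to the same Kodaira type in Table~\ref{table}. Suppose that an isometry $H_2(V\setminus\Delta,\Z)\to H_2(V'\setminus\Delta',\Z)$ matches the periods up to a constant factor. Then $V\setminus\Delta\cong V'\setminus\Delta'$.
\end{lem}

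\begin{proof}
We are given an isometry $g\colon\Delta^\perp\to\Delta'^\perp$ and an isomorphism $\iota\colon\Pic^0(\Delta)\to\Pic^0(\Delta')$ that are compatible with restriction. We may change the signs of both. We claim that, after modifications at nodes, one of $\pm g$ extends to an isometry $\Pic V\to\Pic V'$ matching the boundary components.

If $\Delta$ is irreducible, then $\Delta^\perp=K^\perp$. This lattice distinguishes the two del Pezzo surfaces of degree $8$. A pair of type $(1,n)$ comes from a line and a conic in $\PP^2$ by blowing up $4-n$ points of the conic, and $\Delta^\perp=\mathsf A_{3-n}$. For type $(0,n)$ one also blows up a point of the line, and $\Delta^\perp=\mathsf D_{4-n}$; here an elementary transformation may be needed first if $n=4$. So there is some isometry of Picard lattices matching the boundaries, and it suffices to extend the automorphisms of $\Delta^\perp$.

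Reflections in roots extend. Together with $-1$ they generate the automorphism group of each of these lattices, except for $\mathsf D_4$ and $\mathsf D_2$. For $\mathsf D_4$, blow up a node to get a triangle of lines on a cubic surface. Its stabilizer in $W(\mathsf E_6)$ is $W(\mathsf F_4)=O(\mathsf D_4)$. For $\mathsf D_2=\mathsf A_1\oplus\mathsf A_1$, use the model $(0,0,-2,-2)$. It is the blow-up of $\PP^1\times\PP^1$ at two points on each of two adjacent sides of the toric boundary, and the symmetry of its Picard lattice exchanges the two summands. In both cases we then return to cycles of length two, by making corresponding modifications on the two sides. This proves the claim.

Choose an isomorphism $\Delta\to\Delta'$ that induces $\iota$ and the given matching of components. The two restriction maps $\Pic V\to\Pic\Delta$ now differ by a homomorphism $\Pic V/\Delta^\perp\to\Pic^0(\Delta)$. Since $\Pic^0(\Delta)$ is divisible, this difference can be removed by translating the components of $\Delta$.

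Finally, the restriction map determines the pair. Indeed, our isometry preserves $K$, so it carries a blow-down of $V$ to $\PP^2$ or $\PP^1\times\PP^1$ to such a blow-down of $V'$. The map from $\Delta$ to that surface is given by the complete linear systems of the restricted line or ruling classes. The points blown up are the restrictions of the exceptional classes.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:affine}}

For a Sakai pair, $H_2(X\setminus D,\Z)$ is likewise an extension of $D^\perp$ by $H^1(D,\Z)$. Integrating $\Omega$ gives a homomorphism $D^\perp\to\C$ in the additive case. In the multiplicative case we normalize the period of a generator of $H^1(D,\Z)$ to be $1$. We then get a homomorphism $D^\perp\to\C/\Z\cong\C^*$, whose value on $Z$ is $q^{\pm1}$.

By Sakai's parametrization \cite[Section 5 and Appendix B]{Sak}, all the types in Table~\ref{table} occur, and for each of them every such homomorphism that is non-trivial on $Z$ is realized. For $I_8$ there are two families, with $D^\perp/\Z Z$ equal to $\langle-2\rangle$ and $\langle-8\rangle$.

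A compact irreducible curve in $X\setminus D$ gives a non-zero class of square $-2$ or $0$ with period zero. So each family contains pairs satisfying Theorem~\ref{thm:pairs}. By Lemma~\ref{lem:plumbing}, the lattices $H_2(X\setminus D,\Z)$ of a given type are therefore exactly the lattices $H_2(V\setminus\Delta,\Z)$ of that type.

Now let $(V,\Delta)$ be any pair in the table, with period homomorphism $\Pi$. By the above, there is a Sakai pair of the same type and an isometry $H_2(X\setminus D,\Z)\cong H_2(V\setminus\Delta,\Z)$ matching the periods up to a factor. In the multiplicative case, $\Pi$ maps the radical onto a lattice in $\C$, so $|q|\neq1$.

We check that $X\setminus D$ has no compact curves. Classes of square zero lie in the radical, on which $\Pi$ is injective. If $\alpha\in\Delta^\perp$ is a root, then $\pm\alpha$ have no cohomology on the del Pezzo surface $V$, by Riemann--Roch. Thus $H^0(\alpha)=0$ and $H^1(\alpha-\Delta)=H^1(-\alpha)^*=0$. So $\alpha|_\Delta$ is non-trivial, and $\Pi$ does not vanish on any lift of $\alpha$.

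By Lemmas~\ref{lem:existence} and~\ref{lem:plumbing}, $X\setminus D$ is biholomorphic to a surface $V'\setminus\Delta'$ of the same type, on which $\Omega$ is regular. This surface has $b_1=0$ and hence no non-constant units. So $\Omega$ has divisor $-\Delta'$. Lemma~\ref{lem:Torelli} now gives $V'\setminus\Delta'\cong V\setminus\Delta$. Thus $V\setminus\Delta$ is biholomorphic to the non-affine surface $X\setminus D$. \qed

\section{Discussion of algebraic invariants}

Every affine surface in Theorem~\ref{thm:affine} has logarithmic Kodaira dimension zero. Hence an algebraic surface that is biholomorphic to an affine surface with $\bar\kappa\neq0$ is itself affine.

N\'emethi and Szab\'o \cite{NSz} observed that, for the differential Painlev\'e equations, the change of plumbing graph changes the weights of the mixed Hodge structure. Our classification shows that a change of weights accompanies every biholomorphism between an affine and a non-affine algebraic surface. In Serre's example, $H^1$ has weight $2$ on the affine side and weight $1$ on the other. In the remaining cases both compactifications are rational. Then $\dim\operatorname{Gr}^W_3H^2$ is twice the total genus of the normal crossing boundary, and $\dim\operatorname{Gr}^W_4H^2$ is the first Betti number of its dual graph. In the additive case these dimensions are $(0,1)$ for $V\setminus\Delta$ and $(0,0)$ for $X\setminus D$. In the multiplicative case they are $(2,0)$ and $(0,1)$. Thus affineness of surfaces is preserved by every biholomorphism that respects the weight filtration.

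\end{document}
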